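\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\renewcommand{\O}{\mathcal O}
\newcommand{\fS}{\mathfrak S}
\newcommand{\M}{\mathfrak M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\Prism}{{\mathbf\Delta}}
\newcommand{\Syn}{\mathrm{Syn}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\Tet}{T_{\text{\rm\'et}}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Ext}{Ext}
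\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator{\fib}{fib}

\begin{document}

\title{Resolutions of prismatic $F$-gauges by crystalline lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a finite extension of $\Q_p$. We prove that every coherent prismatic $F$-gauge on $\O_K$ has a finite resolution by vector bundles, and that the category of perfect $F$-gauges on $\O_K$ is the bounded derived category of crystalline $\Z_p$-representations of $G_K$, for the exact structure given by the Nygaard filtration. There is no restriction on $p$, on the ramification or on the weights. The equivalence was known after inverting $p$. The proof rests on a vanishing theorem for the syntomic cohomology of affine $p$-adic formal schemes.
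\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $K$ be a finite extension of $\Q_p$ with residue field $k$ and absolute Galois group $G_K$. Fix a uniformizer $\pi$ with Eisenstein polynomial $E\in\fS:=W(k)[\![u]\!]$. Let $\Rep^\cris_{\Z_p}(G_K)$ be the category of $G_K$-stable lattices in crystalline representations. For such a lattice $T$, let $\M=\M(T)$ be its covariant Breuil--Kisin module (\cite{Kis}). We identify $\varphi^*\M[\frac1E]$ with $\M[\frac1E]$ by Frobenius and write the Nygaard filtration as
\[ \Fil^iT:=\varphi^*\M\cap E^i\M,\qquad i\in\Z. \]
We call a sequence $0\to T'\to T\to T''\to0$ \emph{Nygaard exact} if $0\to\Fil^iT'\to\Fil^iT\to\Fil^iT''\to0$ is exact for all $i$, and we form $D^b(\Rep^\cris_{\Z_p}(G_K))$ with respect to these sequences.

Let $\O_K^\Syn$ be the stack of Drinfeld and Bhatt--Lurie whose quasi-coherent complexes are the prismatic $F$-gauges on $\O_K$ (\cite{Bha}). Refining the theorem of Bhatt--Scholze \cite{BS23}, Bhatt and Lurie construct an equivalence $T\mapsto\cF(T)$ from $\Rep^\cris_{\Z_p}(G_K)$ to the reflexive objects of $\Coh(\O_K^\Syn)$. Our main result is the derived form of this equivalence.

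\begin{theorem}\label{Thm-main}
\begin{enumerate}
\item Every coherent $F$-gauge $F$ on $\O_K$ has a resolution $0\to L_3\to L_2\to L_1\to L_0\to F\to0$ by vector bundles on $\O_K^\Syn$.
\item The natural functors
\[ D^b(\Vect(\O_K^\Syn))\to D^b(\Rep^\cris_{\Z_p}(G_K))\to D^b(\Coh(\O_K^\Syn))\to\Perf(\O_K^\Syn) \]
are equivalences.
\end{enumerate}
\end{theorem}

In particular, $H^i(\O_K^\Syn,\cF(T))$ is the group of Nygaard exact Yoneda $i$-extensions of $\Z_p$ by $T$, for every $i\geq1$. The usual exact sequences cannot be used here. Indeed, the torsion in $H^1(G_K,\Z_p(1-p))$ gives nonsplit crystalline extensions, whereas $H^1(\O_K^\Syn,\O\{1-p\})=0$ by Lemma \ref{lem-positive}.

The resolutions can also be described without $F$-gauges. We say that $T$ has \emph{diagonal shape} if there are a basis $e_1,\dots,e_d$ of $\M(T)$ and integers $r_j$ such that the $E^{r_j}e_j$ form a basis of $\varphi^*\M(T)$. This holds exactly when $\cF(T)$ is a vector bundle (Lemma \ref{lem-shape}).

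\begin{corollary}\label{cor-shape}
Every crystalline lattice $T$ fits in a Nygaard exact sequence $0\to T_1\to T_0\to T\to0$ in which $T_0$ and $T_1$ are crystalline lattices of diagonal shape.
\end{corollary}

Gee, Liu and Savitt \cite{GLS} show that $T$ itself has diagonal shape if $p>2$, $K$ is unramified and the weights lie in $[0,p]$. This can fail for the weights $\{0,p+1\}$, see \cite[Example 6.8]{GLS}.

The question of a derived version of the Bhatt--Scholze theorem is raised in the introduction of \cite{Pen}. After inverting $p$ it was answered by Hauck \cite{Hau} for $K=\Q_p$ and by Pentland \cite{Pen} in general.

\begin{theorem}[Hauck, Pentland]\label{thm-HP}
$\Perf(\O_K^\Syn)[\frac1p]\simeq D^b(\Rep^\cris_{\Q_p}(G_K))$.
\end{theorem}

Earlier descriptions of rational syntomic cohomology by Ext groups are due to Bannai \cite{Ban} and D\'eglise--Nizio\l{} \cite{DN}. The integral results known to us restrict the weights or the degree. For $K$ unramified and weights in $[0,p-2]$, $F$-gauges are compared with Fontaine--Laffaille modules in \cite{TVX}. The $F$-gauges of finite flat group schemes (\cite{MM}) are resolved by those of $p$-divisible groups, by Raynaud's theorem \cite[Th\'eor\`eme 3.1.1]{BBM}. For $T$ with non-negative Hodge--Tate weights, crystalline extensions of $\Z_p$ by $T$ are identified with extensions of $F$-gauges in \cite{CGM}.

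The obstructions to both parts of Theorem \ref{Thm-main} lie in syntomic cohomology of degree at least $2$, which is torsion and so is not seen by Theorem \ref{thm-HP}. We remove them by the following result, which is not special to $\O_K$.

\begin{theorem}\label{Thm-vanish}
Let $R$ be a $p$-torsion free quasi-syntomic ring such that $R/p$ is finite over its subring of $p$-th powers. Let $M$ be a connective perfect $F$-gauge on $R$. Then there is a vector bundle $\cA$ on $R^\Syn$, containing $\O$ as a subbundle, such that $H^i(R^\Syn,M\otimes\cA)=0$ for all $i\geq2$.
\end{theorem}

\begin{corollary}\label{cor-affine}
Let $R$ be as in Theorem \ref{Thm-vanish}.
\begin{enumerate}
\item The functor $D^b(\Vect(R^\Syn))\to\Perf(R^\Syn)$ is fully faithful.
\item If $X=\Spf R$ is smooth over $\O_K$, then $\Perf(X^\Syn)[\frac1p]\simeq D^b(\Loc^\cris_{\Q_p}(X_\eta))$, where $\Loc^\cris_{\Q_p}(X_\eta)$ is the isogeny category of crystalline $\Z_p$-local systems on the generic fibre.
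\end{enumerate}
\end{corollary}

Pentland shows that the analogue of (2) is false for the projective line. We do not know whether the functor in (1) is essentially surjective when $R$ is smooth of positive relative dimension over $\O_K$.

The strategy is to adjoin all $p$-power roots of a few units of $R$, and to cut out of the $F$-gauge of this cover its unipotent part. This part is a union of vector bundles $\cA_m$, and it inherits the acyclicity of the cover. Its quotient by $\cA_m$ has such large weights that it has no cohomology, so a finite $m$ suffices. Over $\O_K$ it follows that quotients of vector bundles are closed under extensions, and Lubin--Tate groups provide enough of them to start a noetherian induction. The $\cA_m$ are an $F$-gauge version of the logarithm sheaf of \cite{BeL}. They are closely related to Drinfeld's formal group (\cite{Dri}, \cite{Man}) and to the descent from relative to absolute prismatic cohomology in \cite{LW} and \cite{AKN}, but we construct them directly.

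\section{Construction of resolutions}

\subsection{Preliminary on $F$-gauges}
Let $R$ be a $p$-torsion free quasi-syntomic ring. The letter $S$ denotes a quasiregular semiperfectoid ring, quasi-syntomic over $R$ or over $\Z_p$ as the context requires. Let $(\Prism_S,I)$ be its initial prism, and let
\[ \cR_S:=\bigoplus_{i\in\Z}\Fil^i\Prism_S\,t^{-i},\qquad \deg t=-1, \]
be the Rees algebra of the Nygaard filtration. Complexes over $\Prism_S$, and the graded pieces $M_i$ of a graded complex $M$ over $\cR_S$, are taken to be derived $(p,I)$-complete. Their tensor products and colimits are derived and completed, and $M/f$ is the cone of $f$. Connective means concentrated in cohomological degrees $\leq0$.

There are two graded ring maps
\[ \cR_S\to\Prism_S[t^{\pm1}],\qquad \cR_S\to\bigoplus_{i\in\Z}I^it^{-i}, \]
given by the inclusion and by Frobenius. Write $j^*_{\rm dR}M$ and $j^*_{\rm HT}M$ for the degree $0$ parts of the two base changes of $M$. An \emph{$F$-gauge} $M$ on $R$ is a family of graded $\cR_S$-complexes $M(S)$ with isomorphisms $j^*_{\rm HT}M(S)\simeq j^*_{\rm dR}M(S)=:M_\Prism(S)$, all compatible with base change in $S$; see \cite[\S5.5, \S6.1]{Bha} and \cite{GL}. It is perfect, a vector bundle, or connective if every $M(S)$ is so. The two base changes give maps $\can,\varphi:M(S)_0\to M_\Prism(S)$. Set $M(R):=R\lim_SM(S)$ and $M_\Prism(R):=R\lim_SM_\Prism(S)$. Then
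\begin{equation}\label{Eq-syn}
R\Gamma(R^\Syn,M)=\fib\bigl(\can-\varphi:M(R)_0\to M_\Prism(R)\bigr).
\end{equation}
The next two lemmas collect the known results that we use.

\begin{lemma}\label{lem-basic}
\begin{enumerate}
\item Let $P\to S$ be a map from a perfectoid ring. Then $\cR_P=\Ainf(P)[a,t]/(at-\xi)$, where $\deg a=1$ and $\varphi(\xi)$ generates $I$. The sequence $(t,a)$ is regular on $\cR_S$. The ring $\cR_S/t$ lives in degrees $\geq0$ and its degree $0$ part is $S$. The graded algebra $\cR_S/(t,a)$ is the $p$-completed divided power algebra of the $p$-completely flat $S$-module $L_{S/P}[-1]$, functorially in the $P$-algebra $S$. Frobenius identifies the completion of $\cR_S[\frac1a]$ with $\bigoplus I^it^{-i}$.
\item If $S\to S'$ is a quasi-syntomic cover (resp.\ finite \'etale), then $\cR_S\to\cR_{S'}$ is $(p,I)$-completely faithfully flat (resp.\ finite \'etale), and its formation commutes with base change in $S$. $F$-gauges, perfect $F$-gauges and vector bundles satisfy quasi-syntomic descent, and so do $M(-)$ and $M_\Prism(-)$ for an $F$-gauge $M$.
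\item There is a line bundle $\O\{1\}$ with $\O\{1\}(S)_i=\Fil^{i+1}\Prism_S\otimes\Prism_S\{1\}$, where $\Prism_S\{1\}/I=I/I^2$. There is a functorial homomorphism
\[ \log_\Prism:T_p(S^\times)\to H^0(S^\Syn,\O\{1\})\subset\Prism_S\{1\} \]
such that $\log_\Prism(z)$ reduces to $[z]-1$ in $I/I^2$.
\item There is a section $v_1\in H^0(\Z_p^\Syn,\O\{p-1\}/p)$ which, in the notation of (1) and after trivializing $\Prism_P\{1\}$, is a unit multiple of $a^pt$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is the Hodge--Tate comparison together with \cite[Theorem 12.2]{BS22}; see also \cite[\S5.5]{Bha}. For (2) see \cite[\S5.5]{Bha} and \cite{GL}, for (3) see \cite[\S\S2.5--2.7, \S7.5]{BL}, and for (4) see \cite[\S6.2]{Bha}.
\end{proof}

If $g:R\to R_1$ is a finite \'etale cover, then by (2) the formula $(g_*M)(S)=M(S\otimes_RR_1)$ defines an exact functor on vector bundles, and
\begin{equation}\label{Eq-projection}
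R\Gamma(R^\Syn,N\otimes g_*M)=R\Gamma(R_1^\Syn,g^*N\otimes M).
\end{equation}

Let $C$ be the completion of $\overline K$, and let $U^0=\O_C$, $U^1=\O_C\widehat\otimes_{\O_K}\O_C,\dots$ be the \v Cech nerve of $\O_K\to\O_C$. The graded ring $\cS:=\fS[a,t]/(at-E)$ is a regular noetherian domain of dimension $3$. It gives a flat cover of $\O_K^\Syn$, and we write $F\mapsto F(\cS)$ for the pullback.

\begin{lemma}\label{lem-OK}
\begin{enumerate}
\item $\Perf(\O_K^\Syn)$ has a bounded $t$-structure, with heart $\Coh(\O_K^\Syn)$, for which $F\mapsto F(\cS)$ is $t$-exact and conservative. A coherent $F$ is connective, and it is a vector bundle if and only if $F(\cS)$ is projective. Each $F(U^n)$ is the base change of $F(\cS)$ along a faithfully flat graded map $\cS\to\cR_{U^n}$, and so is discrete.
\item The \'etale realization $\Tet$ is $t$-exact and symmetric monoidal. If $F$ is coherent and $\Tet(F)$ is finite, then $F$ is killed by a power of $p$.
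\item $\Tet$ is an equivalence from the coherent $F$ with $F(\cS)$ reflexive to $\Rep^\cris_{\Z_p}(G_K)$. For its quasi-inverse $\cF$, the degree $0$ parts of $\cF(T)(\cS)[\frac1a]$ and $\cF(T)(\cS)[\frac1t]$ are $\M(T)$ and $\varphi^*\M(T)$, glued by Frobenius where $at\neq0$.
\item Let $F$ be coherent and killed by $p$. Then
\[ \Tet(F)=\{s\in F(\O_C)_0[\tfrac1I]\mid\can(s)=\varphi(s)\}, \]
and this space spans $F(\O_C)_0[\frac1I]$ over $C^\flat$. An element $s$ is $G_K$-invariant if and only if its two images in $F(U^1)_0[\frac1I]$ agree.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) see \cite[Remark 5.5.19]{Bha} and \cite[\S2.2]{Pen}. For (2) see \cite[\S3.1 and Corollary 1.3]{Pen}. For (3) see \cite[Theorem 6.6.13]{Bha} and \cite[Theorems 1.1, 1.2 and A]{Pen}. Part (4) is the definition of $\Tet$ through the equivalence between Laurent $F$-crystals and Galois representations in \cite[Corollary 3.7]{BS23}.
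\end{proof}

\begin{lemma}\label{lem-shape}
We have $\cF(T)(\cS)=\bigoplus_i\Fil^iT\cdot t^{-i}$. Hence $\cF$ matches the Nygaard exact sequences with the short exact sequences of reflexive $F$-gauges. Moreover $\cF(T)$ is a vector bundle if and only if $T$ has diagonal shape, and then $\cF(T)(\cS)$ is free on generators of degrees $r_1,\dots,r_d$.
\end{lemma}
\begin{proof}
The ideal $(a,t)$ has height $2$. So the reflexive module $\cF(T)(\cS)$ is the intersection of its localizations at $t$ and at $a=Et^{-1}$, which gives the formula. The ring $\cS$ has a unique maximal homogeneous ideal, so a finite projective graded module has a homogeneous basis $f_j$, say of degrees $r_j$. Then $e_j=a^{-r_j}f_j$ is a basis of $\M(T)$ and $E^{r_j}e_j=t^{r_j}f_j$ is a basis of $\varphi^*\M(T)$. Conversely, given such $e_j$, the formula shows that the $a^{r_j}e_j$ form a basis.
\end{proof}

For example, let $T$ be the dual of the Tate module of a one-dimensional $p$-divisible group over $\O_K$. Then $\M/\varphi^*\M$ is free of rank one over $\fS/E$. So $\cF(T)$ is a vector bundle, with one generator in degree $1$ and the others in degree $0$.

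We say that an $F$-gauge $M$ on $R$ has \emph{weights $\geq n$} if $(M(S)/t)_i=0$ for all $i<n$ and all $S$. Since $\cR_S/t$ lives in degrees $\geq0$, such bounds add under tensor products. The line bundle $\O\{-n\}$ has weights $\geq n$. The condition can be checked on a single cover, so every perfect $F$-gauge has weights $\geq-h$ for some $h\geq0$. The following contraction argument is standard.

\begin{lemma}\label{lem-positive}
If $M$ has weights $\geq1$, then $R\Gamma(R^\Syn,M)=0$.
\end{lemma}
\begin{proof}
It suffices to treat a single $S$. Put $N=M_\Prism(S)$. The maps $t:M(S)_{i+1}\to M(S)_i$ are isomorphisms for $i\leq0$. So $\can$ is an isomorphism, and the semilinear endomorphism $\Phi=\varphi\circ\can^{-1}$ of $N$ factors as $N\simeq M(S)_1\to I\otimes N\to N$. Since $\varphi(I)\equiv I^p$ modulo $p$, it sends the $n$-th step of the complete filtration $I^n\otimes N/p$ $(n\geq0)$ to the step $pn+1>n$. Thus $1-\Phi$ is the identity on graded pieces. It is therefore an isomorphism on $N/p$, and hence on $N$.
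\end{proof}

\subsection{Construction of the vector bundles $\cA_m$}
We start with a lemma on ordinary group schemes. Cohomology of an affine flat group scheme is computed by the cobar complex.

\begin{lemma}\label{lem-group}
Let $G=\Spec H$ be an affine flat group scheme over a ring $\Lambda$, let $\omega$ be an invertible $\Lambda$-module, and let $\ell:\omega\to H$ be a linear map with primitive image. Assume that for every $\Lambda$-module $N$ with trivial action
\begin{equation}\label{Eq-hyp}
\ell:N\otimes\omega\xrightarrow{\ \sim\ }H^1(G,N)\quad\text{and}\quad H^i(G,N)=0\ \text{ for } i\geq2 .
\end{equation}
Let $\Spec B$ be a $G$-torsor. Define $A_m\subset B$ by $A_{-1}=0$ and $A_m/A_{m-1}=(B/A_{m-1})^G$. Then $B/A_m$ is flat, and there are canonical isomorphisms $A_m/A_{m-1}\simeq\omega^{\otimes m}$. The $A_m$ and these isomorphisms commute with every base change $\Lambda\to\Lambda'$.
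\end{lemma}
\begin{proof}
Put $Q_m=B/A_{m-1}$. We show by induction that $Q_m$ is flat, that $H^i(G,N\otimes Q_m)=0$ for $i>0$, and that there is an isomorphism $N\otimes\omega^{\otimes m}\simeq H^0(G,N\otimes Q_m)$, functorial in $N$. For $m=0$ this is faithfully flat descent. Assume it for $m$. By functoriality, the injection $N\otimes\omega^{\otimes m}\to N\otimes Q_m$ is obtained by tensoring the one for $N=\Lambda$ with $N$. As this holds for all $N$, the cokernel $Q_{m+1}$ of $\omega^{\otimes m}\to Q_m$ is flat. The long exact sequence gives
\[ H^i(G,N\otimes Q_{m+1})\simeq H^{i+1}(G,N\otimes\omega^{\otimes m}),\qquad i\geq0, \]
and \eqref{Eq-hyp} completes the induction. Taking $N=\Lambda'$ proves the last assertion.
\end{proof}

For the rest of this subsection we only consider those $S$ which admit a ring map from $\O_C$. They form a basis of the topology, so it is enough to define an $F$-gauge on them. The map $\O_C\to S$ is quasi-syntomic because $S$ is $p$-torsion free. Hence $\cR_S$ is completely flat over $\cR_{\O_C}$, its graded pieces are classically $(p,I)$-complete, and $(p,t,a)$ is a regular sequence on it.

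For $x\in S^\times$, let $S_x$ be the $p$-completion of $S[X^{1/p^\infty}]/(X-x)$. This is a quasi-syntomic cover of $S$. The ring $S_1$ represents $T_p\mathbb G_m$, and $S_x$ represents a torsor under it. Let $z\in T_p(S_1^\times)$ be the universal point. By Lemma \ref{lem-basic}(3), $\log_\Prism(z)$ is a graded map
\[ \ell:\O\{-1\}(S)\to\cR_{S_1}. \]
Let $\Lambda$ be an $\cR_S$-algebra in which $(p,I)$ is nilpotent, and let $H$, $B$, $\omega$ be the base changes to $\Lambda$ of $\cR_{S_1}$, $\cR_{S_x}$, $\O\{-1\}(S)$. By Lemma \ref{lem-basic}(2), $G=\Spec H$ is a flat group scheme and $\Spec B$ is a $G$-torsor. The image of $\ell$ is primitive because $\log_\Prism$ is a homomorphism.

\begin{lemma}\label{lem-hyp}
The data $(G,\omega,\ell)$ satisfy \eqref{Eq-hyp}.
\end{lemma}
\begin{proof}
By base change we may take $S=\O_C$. Write $\cR=\cR_{\O_C}$ and $\bar P=\O_C/p$, so that $\cR/(p,t)=\bar P[a]$. Trivialize $\Prism_{\O_C}\{1\}$ and regard $\ell$ as an element of degree $1$ of $\cR_{S_1}$.

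We first compute modulo $(p,t,a)$. The ring $S_1$ is the quotient of the perfectoid ring $\O_C\langle X^{1/p^\infty}\rangle$ by $X-1$. So $L_{S_1/\O_C}[-1]$ is free of rank one, and under the Hodge--Tate comparison its generator $X-1$ is represented by $[z]-1\in I/I^2$; see \cite[Example 7.9]{BS22}. As $\log_\Prism(z)$ is fixed by Frobenius, Lemma \ref{lem-basic}(3) shows that $\ell$ is a generator too. By Lemma \ref{lem-basic}(1) we get
\begin{equation}\label{Eq-Hodge}
\cR_{S_1}/(p,t,a)=\bar P\otimes_{\F_p}\F_p[\Q_p/\Z_p]\otimes_{\F_p}D,\qquad D=\bigoplus_{n\geq0}\F_p\gamma_n(\ell),
\end{equation}
where $\gamma_n$ is the $n$-th divided power. By functoriality, the coproduct is the usual one on the group algebra and sends $\gamma_n(\ell)$ to $\sum_i\gamma_i(\ell)\otimes\gamma_{n-i}(\ell)$. The group $\Spec\F_p[\Q_p/\Z_p]$ is diagonalizable and has no higher cohomology. The trivial representation of $\Spec D$ has the injective resolution $D\to D$, $\gamma_n\mapsto\gamma_{n-1}$, so its cohomology is $\F_p\oplus\F_p\ell[-1]$.

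Now let $\cK$ be the cone of the map from $\cR\oplus\O\{-1\}(\O_C)[-1]$ to the completed cobar complex of $\cR_{S_1}$ given by $1$ and $\ell$. Its terms are flat modulo each power of $(p,I)$. Call an $\cR$-module $N$, killed by a power of $(p,I)$, \emph{good} if the termwise tensor product $N\otimes_\cR\cK$ is acyclic. We must show that every such $N$ is good. Good modules are closed under filtered colimits, and if two terms of a short exact sequence are good then so is the third.

The computation above shows that modules killed by $(p,t,a)$ are good. Let $N$ be a $\bar P$-module. The complex $N[a]\otimes_\cR\cK$ is graded in degrees $\geq0$, and the cone of $a$ on it is acyclic. By induction on the degree it is acyclic, so $N[a]$ is good. A $\bar P[a]$-module $N$ has a resolution $0\to N[a]\to N[a]\to N\to0$, so it is good. It follows that $N$ is good whenever $t$ is locally nilpotent on it.

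In particular $N$ is good if $a$ is invertible on it, for then $t=\xi/a$ is nilpotent. This says that $N'\otimes_{\Ainf}j^*_{\rm HT}\cK$ is acyclic for every $\Ainf$-module $N'$ killed by a power of $(p,I)$. But $j^*_{\rm HT}\cK$ and $j^*_{\rm dR}\cK$ are the same complex, namely the cone formed from $\Prism_{S_1}$ and $\log_\Prism(z)$. So $N$ is good whenever $t$ is invertible on it. For general $N$, the element $t$ is locally nilpotent on the kernel and cokernel of $N\to N[\frac1t]$. Hence $N$ is good.
\end{proof}

For $x\in R^\times$, let $\cB^x$ be the $F$-gauge on $R$ given by $\cB^x(S)=\cR_{S_x}$.

\begin{proposition}\label{prop-construct}
There are vector bundles $\O=\cA^x_0\subset\cA^x_1\subset\cdots$ on $R^\Syn$, with compatible maps to $\cB^x$, such that:
\begin{enumerate}
\item $\cA^x_m/\cA^x_{m-1}\simeq\O\{-m\}$;
\item if $\cA^x_\infty$ denotes their colimit, then multiplication gives an isomorphism
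\[ \bigoplus_{\alpha\in\Z[1/p]\cap[0,1)}X^\alpha\cdot\cA^x_\infty(S)/(p,t)\xrightarrow{\ \sim\ }\cB^x(S)/(p,t), \]
functorial in $S$. Here $X^\alpha\in S_x=(\cB^x(S)/t)_0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Apply Lemmas \ref{lem-group} and \ref{lem-hyp} to $\Lambda=\cR_S/(p,I)^n$. The submodules $A_m$ are graded and compatible as $n$ varies. Their limit, taken degree by degree, is a submodule $\cA^x_m(S)\subset\cB^x(S)$ which is a successive extension of the $\O\{-i\}(S)$, $0\leq i\leq m$. Its formation commutes with base change in $S$.

Both $j^*_{\rm dR}$ and $j^*_{\rm HT}$ take $(\cR_{S_1},\cR_{S_x},\ell)$ to $(\Prism_{S_1},\Prism_{S_x},\log_\Prism(z))$. By the base change assertion of Lemma \ref{lem-group}, $j^*_{\rm dR}\cA^x_m(S)$ and $j^*_{\rm HT}\cA^x_m(S)$ are the same submodule of $\Prism_{S_x}$, with the same identification of the graded pieces. This makes $\cA^x_m$ an $F$-gauge and proves (1).

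The map in (2) is $S_x\otimes_S\cA^x_\infty(S)/(p,t)\to\cB^x(S)/(p,t)$. We may check that it is bijective after a cover of $S$, so we may assume that the torsor is trivial. By base change we may then assume that $x=1$ and $S=\O_C$. Both sides are flat over $\bar P[a]$ and live in degrees $\geq0$, so it suffices to work modulo $a$. In \eqref{Eq-Hodge}, the formula for the coproduct shows that $A_m$ contains $\gamma_0(\ell),\dots,\gamma_m(\ell)$. These span a direct summand of rank $m+1$, and $A_m$ is projective of rank $m+1$, so they span $A_m$. Thus $\bigcup_mA_m=\bar P\otimes D$, and (2) follows from \eqref{Eq-Hodge}.
\end{proof}

\subsection{The cohomology of $M\otimes\cA_m$}\label{subsec-vanish}
Suppose that we are given units $x_0=1+p,x_1,\dots,x_r$ of $R$ which generate $R/p$ as an algebra over its $p$-th powers. For $R=\O_K$ we take $r=1$ and $x_1=1+\pi$. Let $R'$ be the $p$-completion of $R[X_0^{1/p^\infty},\dots,X_r^{1/p^\infty}]/(X_i-x_i)$. It is a quasi-syntomic cover of $R$, and $R'/p$ is semiperfect. It receives a map from the $p$-completion of $\Z_p[X_0^{1/p^\infty}]/(X_0-1-p)$, which is perfectoid because $X_0-1-p$ is distinguished for $\varphi(X_0)=X_0^p$. So $R'$ is quasiregular semiperfectoid. Set
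\[ \cA_m:=\bigotimes_{i=0}^r\cA_m^{x_i}\quad(0\leq m\leq\infty),\qquad\cB:=\bigotimes_{i=0}^r\cB^{x_i}. \]
Then $\cA_\infty/\cA_m$ has weights $\geq m+1$. By Proposition \ref{prop-construct}(2), $\cB(S)/(p,t)$ is a direct sum of copies of $\cA_\infty(S)/(p,t)$, functorially in $S$. Since $\cB(S)=\cR_{S\widehat\otimes_RR'}$, descent gives, for every $F$-gauge $M$,
\begin{equation}\label{Eq-cover}
(M\otimes\cB)(R)=M(R'),\qquad (M\otimes\cB)_\Prism(R)=M_\Prism(R').
\end{equation}

\begin{proposition}\label{prop-vanish}
Let $M$ be a connective perfect $F$-gauge on $R$ with weights $\geq-h$, where $h\geq0$. Then $H^i(R^\Syn,M\otimes\cA_m)=0$ for $i\geq2$ and $m\geq h$.
\end{proposition}
\begin{proof}
The $F$-gauge $M\otimes(\cA_\infty/\cA_m)$ has weights $\geq1$. By Lemma \ref{lem-positive}, it suffices to treat $N:=M\otimes\cA_\infty$.

By \eqref{Eq-cover}, $N(R)/(p,t)$ is a direct summand of $M(R')/(p,t)$, so it is connective. By $p$-completeness, each $(N(R)/t)_i$ is connective.

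Next we show that $N_\Prism(R)$ is connective. For $n\geq0$, the complex $I^n\otimes N_\Prism(S)/(p,I)$ is the degree $n$ part of the base change of $N(S)/(p,t)$ along $\cR_S\to\bigoplus I^it^{-i}$. So it is a direct summand of the analogous complex for $M\otimes\cB$, functorially in $S$. Its limit over $S$ is therefore a direct summand of $I^n\otimes M_\Prism(R')/(p,I)$, and is connective. Thus $N_\Prism(R)/p$ is the limit of a tower of connective complexes whose transition maps are surjective on $H^0$. Such a limit is connective, and hence so is $N_\Prism(R)$.

Since $N$ has weights $\geq-h$, we have $N(R)_{-h}\simeq N_\Prism(R)$. So the cone of $\can:N(R)_0\to N_\Prism(R)$ is a successive extension of the $(N(R)/t)_i$ with $-h\leq i<0$, and is connective. It follows that $N(R)_0$ lies in degrees $\leq1$. By \eqref{Eq-syn}, so does $R\Gamma(R^\Syn,N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-vanish}]
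Choose $b_1,\dots,b_r\in R$ which generate $R/p$ over its $p$-th powers. We use Abhyankar's cover of the affine line by $\mathbb G_m$, and set
\[ R_1=R[x_1,\dots,x_r]/(x_i^{p+1}-b_ix_i+1). \]
Each $x_i$ is a unit, and the derivative of its equation is $-x_i^{-1}$ modulo $p$. So $g:R\to R_1$ is a finite \'etale cover. As $b_i=x_i^p+x_i^{-1}$, the $x_i$ generate $R_1/p$ over its $p$-th powers. Form $\cA_m$ on $R_1^\Syn$. The inclusions $\O\subset g_*\O\subset g_*\cA_m$ are inclusions of subbundles. By \eqref{Eq-projection} and Proposition \ref{prop-vanish}, we can take $\cA=g_*\cA_m$ for $m$ large.
\end{proof}

We will use the theorem in the following form. Let $L$ be a vector bundle and $F$ a connective perfect $F$-gauge. Take $\cA$ for $M=L^\vee\otimes F$ and put $\tilde L=L\otimes\cA^\vee$. Then
\begin{equation}\label{Eq-efface}
\tilde L\to L\text{ is a surjection of vector bundles, and }\Ext^i(\tilde L,F)=0\text{ for } i\geq2.
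\end{equation}
Here and below, $\Ext^i$ is taken in the category of perfect $F$-gauges.

\subsection{Construction of maps to torsion $F$-gauges}
In this subsection $R=\O_K$. If $F$ is coherent, then by Lemma \ref{lem-OK}(1) a section in $H^0(\O_K^\Syn,F)$ is an element $s\in F(\O_C)_0$ such that $\can(s)=\varphi(s)$ and the two images of $s$ in $F(U^1)_0$ agree. If $F$ is killed by $p$, multiplication by $v_1$ is a map $F\to F\{p-1\}$ of coherent $F$-gauges. We first cut out the locus $a=t=0$ by a section of a vector bundle.

\begin{lemma}\label{lem-Hasse}
Assume that $K$ contains $\Q_{p^2}$. There are a vector bundle $V$ of rank $2$ on $\O_K^\Syn$ and a section $\theta\in H^0(\O_K^\Syn,V^\vee/p)$ whose coordinates, in a suitable homogeneous basis of $V^\vee(\O_C)/p$, are $a^p$ and $t$.
\end{lemma}
\begin{proof}
Let $\chi:G_K\to\Z_{p^2}^\times$ be the character of a Lubin--Tate group for $\Z_{p^2}$, and let $L=\cF(\Z_{p^2}(\chi^{-1}))$. By the example after Lemma \ref{lem-shape}, $L$ is a vector bundle with generators in degrees $1$ and $0$. The action of $\Z_{p^2}$ splits $L(\O_C)$ into two summands, one for each embedding $\Z_{p^2}\to\Ainf$. The isomorphism $j^*_{\rm HT}L\simeq j^*_{\rm dR}L$ interchanges them, because $j^*_{\rm HT}$ is a base change along Frobenius. So both have rank one, and $L$ is invertible over $\Z_{p^2}\otimes_{\Z_p}\O$. We order the summands so that their generators have degrees $(1,0)$.

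Let $\sigma$ be the Frobenius of $\Z_{p^2}$. Twisting the action on $L$ by $\sigma$ gives a module $L^\sigma$ with degrees $(0,1)$. Set $V=L^{\otimes p}\otimes(L^\sigma)^{-1}$, with all operations over $\Z_{p^2}\otimes_{\Z_p}\O$. Then $V(\O_C)$ has a basis $e_0,e_1$ of degrees $p$ and $-1$, and modulo $p$ its gluing isomorphism has the form
\[ a^{-p}e_0\mapsto c_0t^{-1}e_1,\qquad ae_1\mapsto c_1t^pe_0,\qquad c_0,c_1\in(\O_C^\flat)^\times . \]
The group $G_K$ acts on $\Tet(V)$ through $\chi^{-p}\sigma(\chi)$, which is trivial modulo $p$. So there is a nonzero invariant $\theta\in\Tet(V^\vee/p)$. Using Lemma \ref{lem-OK}(4), write $\theta(e_0)=\alpha a^p$ and $\theta(e_1)=\beta t$ with $\alpha,\beta\in C^\flat$ not both zero. Since $at=\xi$, the equation $\varphi(\theta)=\can(\theta)$ reads
\[ \alpha^p=c_0\beta,\qquad(\beta\xi)^p=c_1\alpha\xi^p. \]
Comparing valuations, $\alpha$ and $\beta$ are units. Thus $\theta\in V^\vee(\O_C)_0/p$. The two conditions for being a section hold after inverting $I$. They hold before doing so, since $V^\vee(U^1)/p$ and $V^\vee_\Prism(\O_C)/p$ have no $I$-torsion. Rescaling $e_0$ and $e_1$ finishes the proof.
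\end{proof}

\begin{proposition}\label{prop-section}
Let $F\neq0$ be a coherent $F$-gauge on $\O_K$ killed by a power of $p$. Then there is a nonzero map from a vector bundle to $F$.
\end{proposition}

We must find a vector bundle $L$ with $H^0(\O_K^\Syn,L\otimes F)\neq0$. By \eqref{Eq-projection}, we may replace $K$ by a finite unramified extension. We may also replace $F$ by a nonzero subobject. So we assume that $pF=0$, and that $v_1$ is either injective or zero on $F$. We treat the two cases separately.

\subsubsection{The case where $v_1$ is injective}
Modulo $p$ we have $I=(a^pt^p)$, so inverting $v_1$ is the same as inverting $I$, and it inverts $t$. Hence $F(\O_C)_0[\frac1I]\neq0$ and $\Tet(F)\neq0$. The subspace of $\Tet(F)$ fixed by wild inertia is nonzero, and $G_K$ acts on it through a finite tame quotient.

Every finite tame extension of $K$ lies in $K'((-\pi)^{1/(q-1)})$ for some finite unramified $K'/K$ with residue field $\F_q$. Replace $K$ by $K'$. Then $G_K$ acts on our subspace through the reduction $\bar\chi:G_K\to\F_q^\times$ of the Lubin--Tate character $\chi:G_K\to\O_K^\times$ of $\pi$. Every irreducible $\F_p$-representation of $\F_q^\times$ is a quotient of $\F_q(\bar\chi^n)$ for some $n\geq1$, and hence of the $n$-th tensor power of $\O_K(\chi)$ over $\Z_p$. Let $L=\cF(\O_K(\chi^{-1}))^{\otimes n}$, which is a vector bundle by the example after Lemma \ref{lem-shape}. For suitable $n$ we obtain a nonzero invariant $s\in\Tet(L\otimes F)$.

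By Lemma \ref{lem-OK}(4), $s$ lies in $(L\otimes F)(\O_C)_0[\frac1I]$ and satisfies the two conditions for being a section after inverting $I$. For $j$ large, $v_1^js$ lies in $(L\otimes F)\{j(p-1)\}(\O_C)_0$, and after increasing $j$ it satisfies both conditions there. It is a nonzero section of $L\{j(p-1)\}\otimes F$.

\subsubsection{The case where $v_1$ is zero}
We may assume that $K\supset\Q_{p^2}$. Now each $F(U^n)$ is killed by $p$ and by $I$, so no completions are needed below. Take $R'$, $\cA_m$ and $\cB$ as in \S\ref{subsec-vanish}. The complexes $(F\otimes\cB)(U^n)$ are discrete by flatness, and $F(R')$ is connective. So \eqref{Eq-cover} shows that $F(R')$ is discrete and is the equalizer of
\[ (F\otimes\cB)(U^0)\rightrightarrows(F\otimes\cB)(U^1). \]
It is nonzero because $\O_K\to R'$ is a cover, and it is killed by $a^pt$. We claim that $t$ is not injective on it. Otherwise $a^p$ kills it, so $j^*_{\rm HT}F(R')=0$. Then $j^*_{\rm dR}F(R')=0$, so $F(R')[\frac1t]=0$, a contradiction.

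After replacing $F$ by a twist $F\{n\}$, we therefore have a nonzero element of degree $0$ in the equalizer which is killed by $t$. By flatness and Proposition \ref{prop-construct}(2), the kernel of $t$ on $(F\otimes\cB)(U^n)$ is
\[ F(U^n)[t]\otimes_{\cR_{U^n}/(p,t)}\cB(U^n)/(p,t)=\bigoplus\ \bigcup_{m<\infty}(F\otimes\cA_m)(U^n)[t], \]
compatibly with the face maps. Here $[t]$ denotes the kernel of $t$. Take a nonzero component of our element. For some $m$, and with $G=F\otimes\cA_m$, we get a nonzero $s\in G(U^0)_0$ such that $ts=0$ and the two images of $s$ in $G(U^1)_0$ agree. In particular $\can(s)=0$. If $\varphi(s)=0$, then $s$ is a nonzero section of $G$ and we are done.

Suppose that $y:=\varphi(s)\neq0$. Put $G_j=G\otimes(V^\vee)^{\otimes j}$, with transition maps $G_j\to G_{j+1}$ given by the section $\theta$ of Lemma \ref{lem-Hasse}. Let $U$ be $U^0$ or $U^1$. As $at$ is nilpotent on $G_j(U)$, the kernel and cokernel of
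\[ G_j(U)\to G_j(U)[\tfrac1t]\oplus G_j(U)[\tfrac1a] \]
are local cohomology modules for the ideal $(a,t)$. So each of their elements is killed by a power of this ideal. The coordinates of $\theta$ lie in $(a,t)$, so we get an isomorphism
\[ (\can,\varphi):\varinjlim_jG_j(U)_0\xrightarrow{\ \sim\ }\varinjlim_jG_{j,\Prism}(U)\oplus\varinjlim_jG_{j,\Prism}(U). \]
The two images of $y$ in $G_\Prism(U^1)$ agree. Hence, for $j$ large, there is $s'\in G_j(U^0)_0$ whose two images in $G_j(U^1)_0$ agree and for which
\[ \can(s')=\varphi(s')=y\otimes\theta^{\otimes j}. \]
So $s'$ is a section of $G_j$. It is nonzero, because $\theta$ generates a free direct summand once $t$ is inverted. This completes the proof of Proposition \ref{prop-section}. \qed

\subsection{The proof of Theorem \ref{Thm-main}}

\subsubsection{The resolutions}
Call a coherent $F$-gauge on $\O_K$ \emph{covered} if it is a quotient of a vector bundle.

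\begin{lemma}\label{lem-extension}
An extension of covered $F$-gauges is covered.
\end{lemma}
\begin{proof}
Let $0\to F'\to F\to F''\to0$ be exact, and let $L'\to F'$ and $L''\to F''$ be surjections from vector bundles. Let $N$ be the kernel of $L'\to F'$. By \eqref{Eq-efface} we may assume that $\Ext^2(L'',N)=0$. Then the class of $F\times_{F''}L''$ in $\Ext^1(L'',F')$ comes from an extension $0\to L'\to L\to L''\to0$. The middle term $L$ is a vector bundle, and it surjects onto $F\times_{F''}L''$ and hence onto $F$.
\end{proof}

First let $F$ be killed by a power of $p$. As $\cS$ is noetherian, $F$ has a maximal covered subobject $F'$. If $F/F'\neq0$, then it has a nonzero covered subobject by Proposition \ref{prop-section}. The preimage of this subobject in $F$ is covered by Lemma \ref{lem-extension}, contrary to maximality. So $F$ is covered.

Next let $F$ be reflexive. We use Serre's construction of vector bundles as extensions. The module $F(\cS)$ is a second syzygy over a regular ring of dimension $3$, so it has projective dimension at most $1$. Hence the derived dual $F^\vee$ has only the cohomology objects $F^*=\cH^0(F^\vee)$ and $Q=\cH^1(F^\vee)$. By Lemma \ref{lem-OK}(2), $\Tet(Q)=0$ and $Q$ is killed by a power of $p$. So there is a surjection $L\to Q$ from a vector bundle, and by \eqref{Eq-efface} we may assume that $\Ext^2(L,F^*)=0$. Then $L\to Q$ lifts to a map $L\to F^\vee[1]$, that is, to an extension
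\[ 0\to L^\vee\to L_0\to F\to0. \]
We have $L_0^\vee=\fib(L\to F^\vee[1])$, which lies in degree $0$ because $L\to Q$ is surjective. Thus $\Ext^i_\cS(L_0(\cS),\cS)=0$ for $i>0$. So $L_0(\cS)$ is projective and $L_0$ is a vector bundle. Hence $F$ is covered. By Lemma \ref{lem-shape}, this sequence for $F=\cF(T)$ also proves Corollary \ref{cor-shape}.

Now let $F$ be arbitrary, and let $F'$ be the image of $F\to F^{**}$. The kernel and cokernel of this map have finite \'etale realization, so they are killed by some $p^n$. Then $F'$ contains $p^nF^{**}\simeq F^{**}$, with quotient killed by $p^n$. By Lemma \ref{lem-extension} and the two cases above, $F'$ and $F$ are covered. So every coherent $F$-gauge has a left resolution by vector bundles. Its third syzygy is a vector bundle, since $\cS$ has global dimension $3$. This proves Theorem \ref{Thm-main}(1).

\subsubsection{The equivalences}
We use the following standard criterion; compare \cite[Proposition 3.1.16]{BBD}.

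\begin{lemma}\label{lem-criterion}
Let $\cV$ be a full additive subcategory of a stable $\infty$-category $\mathcal D$, closed under extensions and with no negative Ext groups, with its induced exact structure. Assume that for all $F,G\in\cV$ and $i\geq2$, each class in $\Ext^i_{\mathcal D}(F,G)$ is killed by pullback along an admissible epimorphism $\tilde F\to F$ of $\cV$. Then $D^b(\cV)\to\mathcal D$ is fully faithful.
\end{lemma}
\begin{proof}
We must show that $\Ext^i_\cV(F,G)\to\Ext^i_{\mathcal D}(F,G)$ is bijective. This is clear for $i\leq1$, and we argue by induction on $i$. A class on either side is killed by some admissible epimorphism $\tilde F\to F$, with kernel $N$. It therefore lies in the subgroup
\[ \mathrm{coker}\bigl(\Ext^{i-1}(\tilde F,G)\to\Ext^{i-1}(N,G)\bigr) \]
on that side. By induction these two cokernels agree, which gives both injectivity and surjectivity.
\end{proof}

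Let $\cV$ be the category of vector bundles, of reflexive $F$-gauges, or of coherent $F$-gauges on $\O_K$. Each is closed under extensions and under kernels of surjections in $\Coh(\O_K^\Syn)$. By Lemma \ref{lem-shape}, the second is $\Rep^\cris_{\Z_p}(G_K)$ with the Nygaard exact sequences. Given $F,G\in\cV$, choose a surjection $L\to F$ from a vector bundle. By \eqref{Eq-efface} we may assume that $\Ext^i(L,G)=0$ for $i\geq2$. So $D^b(\cV)\to\Perf(\O_K^\Syn)$ is fully faithful by Lemma \ref{lem-criterion}. Its essential image is stable under cones and contains every coherent $F$-gauge by part (1). As the $t$-structure is bounded, the functor is an equivalence. This holds for all three choices of $\cV$, which proves Theorem \ref{Thm-main}(2). \qed

\subsubsection{The proof of Corollary \ref{cor-affine}}
Vector bundles on $R^\Syn$ are closed under extensions, and they have no negative Ext groups by \eqref{Eq-syn}. So (1) follows from \eqref{Eq-efface} and Lemma \ref{lem-criterion}.

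For (2) we use \cite[\S2.2 and Corollary 1.3]{Pen}: the category $\Perf(X^\Syn)[\frac1p]$ has a bounded $t$-structure, and the \'etale realization is $t$-exact and identifies its heart $\Coh(X^\Syn)[\frac1p]$ with $\Loc^\cris_{\Q_p}(X_\eta)$. Let $F$ and $G$ be in the heart. The \'etale realization is symmetric monoidal, so it sends $F^\vee\otimes G$ to a local system. Hence $F^\vee\otimes G$ is isomorphic, in the isogeny category, to a coherent $F$-gauge $M$. Choose $\cA$ for $M$ by Theorem \ref{Thm-vanish}. Then $F\otimes\cA^\vee\to F$ is an epimorphism in the heart, and
\[ \Ext^i(F\otimes\cA^\vee,G)[\tfrac1p]=H^i(X^\Syn,M\otimes\cA)[\tfrac1p]=0,\qquad i\geq2. \]
By Lemma \ref{lem-criterion}, $D^b(\Loc^\cris_{\Q_p}(X_\eta))\to\Perf(X^\Syn)[\frac1p]$ is fully faithful. It is essentially surjective because the $t$-structure is bounded. \qed

\begin{thebibliography}{BS23}

\bibitem[AKN]{AKN} B. Antieau, A. Krause and T. Nikolaus, \emph{On the $K$-theory of $\Z/p^n$}, arXiv:2405.04329.

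\bibitem[Ban]{Ban} K. Bannai, \emph{Syntomic cohomology as a $p$-adic absolute Hodge cohomology}, Math. Z. \textbf{242} (2002).

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[BeL]{BeL} A. Beilinson and A. Levin, \emph{The elliptic polylogarithm}, in Motives, Proc. Sympos. Pure Math. \textbf{55}, Part 2, 1994.

\bibitem[BBM]{BBM} P. Berthelot, L. Breen and W. Messing, \emph{Th\'eorie de Dieudonn\'e cristalline II}, Lecture Notes in Math. \textbf{930}, 1982.

\bibitem[Bha]{Bha} B. Bhatt, \emph{Prismatic $F$-gauges}, lecture notes, Princeton University, 2022.

\bibitem[BL]{BL} B. Bhatt and J. Lurie, \emph{Absolute prismatic cohomology}, arXiv:2201.06120.

\bibitem[BS22]{BS22} B. Bhatt and P. Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. \textbf{196} (2022).

\bibitem[BS23]{BS23} B. Bhatt and P. Scholze, \emph{Prismatic $F$-crystals and crystalline Galois representations}, Camb. J. Math. \textbf{11} (2023).

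\bibitem[CGM]{CGM} P. \v Coupek, E. Gazaki and A. Marmora, \emph{Exactness property of Breuil--Kisin functors and Bloch--Kato Selmer groups}, arXiv:2603.26035.

\bibitem[DN]{DN} F. D\'eglise and W. Nizio\l, \emph{On $p$-adic absolute Hodge cohomology and syntomic coefficients, I}, Comment. Math. Helv. \textbf{93} (2018).

\bibitem[Dri]{Dri} V. Drinfeld, \emph{A $1$-dimensional formal group over the prismatization of $\Spf\Z_p$}, arXiv:2107.11466.

\bibitem[GLS]{GLS} T. Gee, T. Liu and D. Savitt, \emph{The Buzzard--Diamond--Jarvis conjecture for unitary groups}, J. Amer. Math. Soc. \textbf{27} (2014).

\bibitem[GL]{GL} H. Guo and S. Li, \emph{Frobenius height of prismatic cohomology with coefficients}, arXiv:2309.06663.

\bibitem[Hau]{Hau} M. Hauck, \emph{A stacky approach to $p$-adic Hodge theory}, arXiv:2409.10557.

\bibitem[Kis]{Kis} M. Kisin, \emph{Crystalline representations and $F$-crystals}, in Algebraic geometry and number theory, Progr. Math. \textbf{253}, 2006.

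\bibitem[LW]{LW} R. Liu and G. Wang, \emph{Topological cyclic homology of local fields}, Invent. Math. \textbf{230} (2022).

\bibitem[MM]{MM} K. Madapusi and S. Mondal, \emph{Perfect $F$-gauges and finite flat group schemes}, arXiv:2509.01573.

\bibitem[Man]{Man} D. Manam, \emph{On the Drinfeld formal group}, arXiv:2403.02555.

\bibitem[Pen]{Pen} D. Pentland, \emph{Syntomification and crystalline local systems}, arXiv:2510.16961.

\bibitem[TVX]{TVX} G. Terentiuk, V. Vologodsky and Y. Xu, \emph{Prismatic $F$-gauges and Fontaine--Laffaille modules}, arXiv:2402.17755.

\end{thebibliography}

\end{document}
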